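\documentclass[11pt]{amsart}

\usepackage{enumitem}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[square]{natbib}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TV}{\mathrm{TV}}

\title{Critical exponent bounds for activated random walk via optimal stopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the odometer of activated random walk in a ball of radius $L$ in $\Z^d$ equals the value of an optimal stopping problem up to an error $L^{2-\alpha}$, where $\alpha>0$ depends only on $d$. In the stationary driven-dissipative system it follows that the number of particles is within $L^{d-\alpha}$ of the critical density times the volume, that an avalanche reaches the boundary with probability at least $L^{-d+\alpha}$, and that $L^{d-\alpha}$ added particles erase the current state. For $d=1$ this puts the three critical exponents of Johnson, Junge, and Meisel strictly below one, solving a problem they raised. We also prove the cutoff conjecture of Levine and Liang in every dimension, with a window smaller than the mixing time by a power of $L$, and show that the subcritical odometer diverges at most polynomially at the critical density.
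\end{abstract}
\maketitle

{\small\tableofcontents}

\section{Introduction}

\textbf{Activated random walk} (ARW) is a stochastic relative of the sandpile of \citet{BTW}. Active particles perform independent simple random walks on $\Z^d$ at rate one. A particle that is alone at its site falls asleep at rate $\lambda\in(0,\infty)$, and it wakes when another particle arrives. By a theorem of \citet{RSZ}, there is a \textbf{critical density} $\zeta_c=\zeta_c(d,\lambda)$ such that an ergodic configuration of active particles fixates almost surely if its density is below $\zeta_c$, and almost surely does not if its density is above $\zeta_c$. One has $0<\zeta_c\leq1$; see \citet{Rolla}.

When particles are fed into a finite set and killed on leaving it, ARW is expected to reach a critical state governed by power laws. On an interval, \citet[Section~1.4]{JJM} single out three exponents of this state. They describe the deviation of the particle number from its critical value, the tail of the avalanche area, and the time needed to forget a stationary sample. The known estimates bound each exponent by $1$, and those authors raise the problem of obtaining a strict inequality for any of them. We prove all three strict inequalities, together with analogues in every dimension.

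We deduce them from an extension to ARW of the optimal stopping representation that \citet{BPS} gave for the divisible sandpile. A \textbf{ball} of radius $L$ is a set $\{x\in\Z^d:|x-x_0|_2\leq L\}$ with $x_0\in[0,1)^d$, so every interval of $\Z$ is a translate of a ball. The \textbf{cube} of radius $L$ is $Q_L\coloneqq[-L,L]^d\cap\Z^d$. Start $\sigma(x)$ active particles at each site $x$ of a finite set $D$, and kill particles that leave $D$. The \textbf{odometer} $u(x)$ is the total number of jumps made from $x$. Let $(X_k)$ be discrete-time simple random walk and $T_D$ its exit time from $D$.

\begin{theorem}[Random walk representation]\label{thm:OS}
For every $d\geq1$ there are $\alpha>0$ and $L_0$ such that the following holds for all $\lambda$ and all $L\geq L_0$. Let $D$ be a ball or cube of radius $L$, let $\sigma\leq L^\alpha$ be deterministic, and set
\[
v(x)\coloneqq\sup_{T\leq T_D}\E_x\Bigl[\sum_{k<T}\bigl(\sigma(X_k)-\zeta_c\bigr)\Bigr],
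\]
where $T$ ranges over stopping times. Then $\P\bigl(\max_D|u-v|>L^{2-\alpha}\bigr)\leq e^{-L^\alpha}$.
\end{theorem}

We next define the \textbf{driven-dissipative chain} on $D$. Its states are the configurations $\eta\in\{0,1\}^D$ of sleeping particles. In one step, an active particle is added at a uniform site and ARW runs until all particles left in $D$ sleep. The activity caused by one added particle is an \textbf{avalanche}. Write $\mathcal P$ for the transition matrix and $|\eta|$ for the number of particles. The stationary law $\pi_D$ is the law of the state reached from one active particle per site, and it is also preserved by adding a particle at any fixed site \citep{LL}. The next three theorems use the constants $\alpha$ and $L_0$ of Theorem~\ref{thm:OS}.

\begin{theorem}[Critical exponents]\label{thm:exp}
Let $d\geq1$, let $D$ be a ball of radius $L\geq L_0$, and let $\eta\sim\pi_D$.
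\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(Fluctuations)} $\P\bigl(\bigl||\eta|-\zeta_c\#D\bigr|>L^{d-\alpha}\bigr)\leq e^{-L^\alpha}$.
\item \textup{(Avalanches)} For every $x\in D$, the avalanche caused by adding a particle to $\eta$ at $x$ leaves $D$ with probability at least $L^{-d+\alpha}$. If $d=1$, $k\geq(\log L)^{1/\alpha}$ is an integer, and $x+Q_k\subseteq D$, then it leaves $x+Q_k$ with probability at least $k^{-1+\alpha}$.
\item \textup{(Remixing)} $\E\|\mathcal P^t(\eta,\cdot)-\pi_D\|_{\TV}\leq e^{-L^\alpha}$ for all $t\geq L^{d-\alpha}$. For $d=1$ this also holds if every particle is added at the origin.
\end{enumerate}
\end{theorem}

\begin{theorem}[Cutoff]\label{thm:cutoff}
Let $d\geq1$ and let $D$ be a ball of radius $L\geq L_0$. Then
\[
\max_\eta\|\mathcal P^t(\eta,\cdot)-\pi_D\|_{\TV}\ 
\begin{cases}
\geq1-e^{-L^\alpha}&\text{if }t<\zeta_c\#D-L^{d-\alpha},\\
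\leq e^{-L^\alpha}&\text{if }t\geq\zeta_c\#D+L^{d-\alpha}.
\end{cases}
\]
\end{theorem}

\begin{theorem}[Near-critical odometer]\label{thm:sub}
Start ARW on $\Z^d$ from i.i.d.\ Bernoulli active particles of density $\zeta<\zeta_c$, and let $u_\infty$ be its odometer. There is $C=C(d)$ such that $\P(u_\infty(0)>t)\leq e^{-t^\alpha}$ for all $t\geq C(\zeta_c-\zeta)^{-1/\alpha}$. In particular, $\E[u_\infty(0)]=O\bigl((\zeta_c-\zeta)^{-1/\alpha}\bigr)$.
\end{theorem}

Theorem~\ref{thm:OS} is proved in Section~\ref{sec:rep} with a constant $\zeta_*$ in place of $\zeta_c$. Section~\ref{sec:sub} identifies the two constants and proves Theorem~\ref{thm:sub}. Theorems~\ref{thm:exp} and~\ref{thm:cutoff} are proved in Section~\ref{sec:exp}. The exponent $\alpha$ is small and we do not compute it.

\subsection{Proof ideas}
The stopping value $v$ is the least nonnegative solution of a local inequality. By the least action principle the same is true of $u$, so both can be bounded by sliding a barrier until it touches. This replaces the random flow into a subcube by one of a short list of deterministic flows. For a large deterministic flow, the configuration left in the subcube has exactly the stationary law.

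The main task is to show that the Green potential of a stationary configuration concentrates at a power-law rate (Section~\ref{sec:conc}). To each scale we attach an interval of densities compatible with that potential. The argument has three parts.
\begin{itemize}
\item \textit{Nesting.} A barrier can be bent around one bad subcube, so a failure at the next scale requires two. Hence the intervals are nested. If an endpoint barely moves, then the corresponding one-sided bound is very accurate.
\item \textit{Regularity.} The potential is H\"older continuous in units of the current length of the interval.
\item \textit{Traps.} With probability at least $1/4$, a subcube contains a region where the potential beats one of the two bounds by a fixed fraction of that length. Stopping the walk in such a region improves the bound throughout a larger cube.
\end{itemize}
The intervals therefore shrink geometrically.

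\subsection{Related work}
For surveys of ARW see \citet{Rolla} and \citet{LS}. On an interval of length $n$, \citet{HJJ} proved the density conjecture $|\eta|=\zeta_cn+o(n)$; \citet{Forien} gave another proof. \citet{HJJM26} showed that avalanches reach distance $k$ with probability at least $1/k$. \citet{JJM} improved this by an unspecified diverging factor when $k/\log n\to\infty$, and proved remixing in $o(n)$ steps. We use their argument to pass from fluctuations to avalanches. We do not assume the density conjecture in any dimension.

Cutoff at the stationary density was conjectured by \citet{LL}, who proved mixing by time $(1+o(1))\#D$; see also \citet[Section~5.4]{LS}. \citet{BS} proved cutoff in separation distance at time $\#D$. \citet{HJJM25} proved the conjecture for $d=1$ with window $o(n)$, and Lemma~\ref{lem:TV} is a version of their mixing criterion. For $d=1$ and fixed $\zeta<\zeta_c$, \citet{JR} found the exact stretched-exponential order of the odometer tail.

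From \citet[Sections~3 and~6.2]{BPS} we take the stopping representation and the idea of stopping the walk in a favorable trap. \citet{BP} wrote the odometer of the parking process, in which settled particles never wake, as a stopping value plus a martingale-type error. Lemma~\ref{lem:noise} controls an error of the same kind. Pushing two monotone one-sided quantities together is a strategy from nonlinear stochastic homogenization \citep{CS,AS}. Our regularity argument is in the spirit of \citet{AL}, and multiscale barrier arguments were used for pinned interfaces by \citet{BT}.

\subsection{Notation and setup}
Let $\N=\{0,1,\ldots\}$. We write $|x|$ for the $\ell^\infty$ norm of a site and $\|g\|$ for the supremum norm of a function. The outer boundary of $D$ is $\partial D$, and $\overline D\coloneqq D\cup\partial D$. Constants $c,C$ and the meaning of ``large'' depend only on $d$. Let $P$ be the transition operator of the walk and $\Delta\coloneqq P-I$. Set
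\[
G_Dg(x)\coloneqq\E_x\sum_{k<T_D}g(X_k),\qquad H_Dg(x)\coloneqq\E_xg(X_{T_D}),\qquad e_D\coloneqq G_D1,\qquad e_L\coloneqq e_{Q_L}.
\]
Thus $g=H_Dg-G_D\Delta g$. The kernel of $G_D$ is written $G_D(x,y)$. We use the following standard facts, which follow from gambler's ruin and the difference estimates in \citet[Chapters~4--6]{LawlerLimic}.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} For $L\geq3$ we have $e_L\leq2dL^2$, $e_L(0)\geq L^2$, and $e_L\geq L^2/4$ on $Q_{L/2}$.
\item\label{F2} If $D\subseteq Q_{2L}$, then $G_D\one_{z+Q_s}\leq C(s+1)L$. In particular, $G_D(x,y)\leq CL$.
\item\label{F3} If $D$ is a ball or cube of radius $L$, then $G_Dg$ is $CL\|g\|$-Lipschitz on $\Z^d$.
\item\label{F4} A function harmonic on $Q_s$ with oscillation at most $1$ on $\partial Q_s$ is $(C/s)$-Lipschitz on $Q_{3s/4}$.
\end{enumerate}
A \textbf{grid cube} of radius $s$ is a set $z+Q_s$ with $z\in s\Z^d$. Its \textbf{core} is $z+Q_{s/2}$. The cores cover $\Z^d$.

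\section{Least action and restarting}\label{sec:least}

We use the sitewise construction \citep[Section~2]{Rolla}. Each site $x$ carries jumps $J_1(x),J_2(x),\ldots$, uniform on its neighbors, and marks $\omega_0(x),\omega_1(x),\ldots$, Bernoulli with mean $\lambda/(1+\lambda)$. All of these instructions are independent. The event $\omega_k(x)=1$ means that a sleep instruction occurs after the $k$-th jump from $x$ and before the next. Given $\sigma,f\colon\Z^d\to\N$, set
\[
\eta_f(x)\coloneqq\sigma(x)-f(x)+\sum_y\#\{k\leq f(y):J_k(y)=x\}.
\]

A \textbf{capacity} is an array $c_k(x)\in\{0,1\}$ independent of the jumps. Given a finite set $D$ and boundary data $b\colon\Z^d\setminus D\to\N$, call $f$ \textbf{feasible} if $f=b$ off $D$ and $\eta_f(x)\leq c_{f(x)}(x)$ on $D$. Moving every particle until it exits $D$ gives a feasible function almost surely. Since $\eta_f(x)$ is nondecreasing in $f(y)$ for $y\neq x$, feasible functions are closed under minima. So there is a least one, $f$. Lowering $f(x)$ by one can violate only the constraint at $x$. Hence, on $D$,
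\begin{equation}\label{eq:min}
\eta_f(x)\geq c_{f(x)-1}(x)\ \text{ if }f(x)>0,\qquad\eta_f(x)\geq\sigma(x)\ \text{ if }f(x)=0.
\end{equation}
In particular $\eta_f\in\{0,1\}$ on $D$. For a deterministic function $n$, the event $\{f=n\}$ says that $n$ is feasible and no smaller function is. It is therefore determined by the capacity and the jumps $J_k(y)$ with $k\leq n(y)$ and $y\in\overline D$. We call this the \textbf{stopping property}.

For the capacity $\omega$, write $u_D^{\sigma,b}$ for the least feasible function and $\eta_D^{\sigma,b}$ for the resulting configuration on $D$. The least action principle says that $u_D^{\sigma,0}$ is the ARW odometer. Indeed, the odometer is feasible. Conversely, let $f$ be feasible and consider the first jump that takes some site $x$ beyond $f(x)$. Just before it, $x$ holds at most $\eta_f(x)$ particles. So it holds exactly one and $\omega_{f(x)}(x)=1$. That particle is then asleep and cannot jump. The same argument allows initially sleeping particles, if we count them in $\sigma$ and set $\omega_0=1$ at their sites. This extension is needed only in Section~\ref{sec:exp}.

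\begin{lemma}[Comparison]\label{lem:comp}
Let $u=u_D^{\sigma,b}$ and $B\subseteq D$. If $u\leq b'$ on $\partial B$, then $u\leq u_B^{\sigma,b'}$ on $B$. If $u\geq b'$ on $\partial B$, then $u\geq u_B^{\sigma,b'}$ on $B$. When $b=0$, the first statement holds for every finite $B$.
\end{lemma}
\begin{proof}
In the first case, replacing $u$ on $B$ by $\min(u,u_B^{\sigma,b'})$ preserves feasibility in $D$. In the second, the function equal to $u$ on $B$ and to $b'$ elsewhere is feasible in $B$.
\end{proof}

\begin{lemma}[Averaging the jumps]\label{lem:noise}
Let $L$ be large, let $D\subseteq Q_{2L}$, and let $\sigma,b$ be deterministic with $H_Db+G_D\sigma\leq L^{9/4}$ on $\overline D$. For any capacity, with probability at least $1-\exp(-L^{1/7})$ the least feasible function satisfies
\begin{equation}\label{eq:noise}
\|f-H_Db-G_D(\sigma-\eta_f)\|\leq L^{7/4}.
\end{equation}
\end{lemma}
\begin{proof}
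Call the function inside the norm $w$. Fix $x\in D$ and let $g=G_D(x,\cdot)$. The identity $f=H_Db-G_D\Delta f$ gives
\[
w(x)=\sum_{y\in\overline D}\sum_{k\leq f(y)}\bigl(g(J_k(y))-Pg(y)\bigr).
\]
Let $\Lambda_y(\theta)$ be the logarithmic moment generating function of one summand at $y$. Let $\widetilde\P$ be the product law in which each jump is tilted by $e^{\theta g}$. By the stopping property,
\[
\E\exp\Bigl(\theta w(x)-\sum_yf(y)\Lambda_y(\theta)\Bigr)=\sum_n\widetilde\P(f=n)\leq1.
\]
Hoeffding's lemma and \ref{F2} give
\[
\sum_y\Lambda_y(\theta)\leq\frac{\theta^2}2\sum_y\sum_{z\sim y}(g(z)-g(y))^2=2d\theta^2G_D(x,x)\leq C\theta^2L.
\]
Hence $\P(\max_{\overline D}f\leq R,\ \|w\|>R^{3/4})\leq CL^d\exp(-cR^{1/2}/L)$. Discard these events for $R_j=2^jL^{7/3}$, $j\geq0$; their total probability is at most $\exp(-L^{1/7})$. Let $j$ be least with $\max_{\overline D}f\leq R_j$. If $j\geq1$, then $R_j/2<L^{9/4}+R_j^{3/4}$, which is false. So $j=0$ and $\|w\|\leq L^{7/4}$.
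\end{proof}

Call an event \textbf{negligible} if its probability is $O(\exp(-L^{1/7}))$. We will discard at most $\exp(L^{1/10})$ negligible events at a time, at a total cost of at most $\exp(-L^{1/8})$.

Define the \textbf{retained potential} $F_D^{\sigma,b}\coloneqq G_D\eta_D^{\sigma,b}$, and abbreviate $F_L\coloneqq F_{Q_L}^{1,0}$. Note that $0\leq F_D^{\sigma,b}\leq e_D$. Part~(a) of the next lemma is the exact sampling theorem of \citet{LL}.

\begin{lemma}[Restarting]\label{lem:restart}
Let $\sigma$ and $b$ be deterministic. In \textup{(b)} and \textup{(c)}, assume that $D=z+Q_s$ with $s\geq L^{9/10}$ and that the hypotheses of Lemma~\ref{lem:noise} hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\sigma\geq1$ on $D$, then $\eta_D^{\sigma,b}\sim\pi_D$.
\item If $b\geq3ds^2$ on $\partial D$, there is a coupling with $F_D^{\sigma,b}=F_D^{1,0}$ off a negligible event.
\item There is always a coupling with $F_D^{\sigma,b}\leq F_D^{1,0}+3L^{7/4}$ off a negligible event.
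\end{enumerate}
\end{lemma}
\begin{proof}
For $\tau\in\{0,1\}^D$, let $f^\tau$ be the least feasible function for the capacity $c_k(x)=\tau(x)$. By the stopping property, the shifted instructions $J_{f^\tau(x)+k}(x)$ and $\omega_{f^\tau(x)+k}(x)$ have the original law and are independent of $\eta_{f^\tau}$. We mark objects built from them with a tilde.

Take first $\tau\equiv1$ and write $f=f^\tau$. Every function feasible for $\omega$ dominates $f$. Hence $u_D^{\sigma,b}=f+\tilde u_D^{\eta_f,0}$ and $\eta_D^{\sigma,b}=\tilde\eta_D^{\eta_f,0}$. If $\sigma\geq1$, then $\eta_f\equiv1$ by \eqref{eq:min}, proving (a). In case (b), \eqref{eq:noise} gives $f\geq3ds^2-e_D-L^{7/4}>0$ on $D$, so again $\eta_f\equiv1$.

For (c), conditioning on $\eta_f$ reduces the claim to $\sigma=\tau\leq1$ and $b=0$. Form $f^\tau$ from the initial configuration $1$. Then $\eta_{f^\tau}=\tau$ by \eqref{eq:min}, so $f^\tau+\tilde u_D^{\tau,0}$ is feasible for $\omega$ and dominates $u_D^{1,0}$. Applying \eqref{eq:noise} to these three functions gives
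\[
e_D-F_D^{1,0}\leq G_D(1-\tau)+G_D\tau-\tilde F_D^{\tau,0}+3L^{7/4}.\qedhere
\]
\end{proof}

\section{Concentration of the retained potential}\label{sec:conc}

Fix $m\coloneqq8d+28$. The goal of this section is the following estimate.

\begin{proposition}\label{prop:conc}
There are integers $K,\ell_0\geq2$ and $\alpha_0\in(0,1/20]$, depending only on $d$, and there is $\zeta_*=\zeta_*(d,\lambda)\in[0,1]$, such that for $\ell_n\coloneqq K^n\ell_0$ and all $n\geq0$ and $r>0$,
\[
\P\bigl(\|F_{\ell_n}-\zeta_*e_{\ell_n}\|>r\ell_n^2\bigr)\leq(C\ell_n^{-\alpha_0}/r)^m.
\]
\end{proposition}

Given a trial density $\zeta\in[-2,3]$, write $Y_L\coloneqq\zeta e_L-F_L$. This function vanishes off $Q_L$.

\begin{lemma}[Local comparison]\label{lem:local}
Let $L$ be large, let $B=z+Q_s\subseteq Q_L$, and let $\phi$ be deterministic with $\|\phi\|\leq L^{11/5}$. There are random functions $Y',Y''$, determined by the instructions on $\overline B$ and each distributed as $Y_s(\cdot-z)$, such that off a negligible event,
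\begin{align*}
Y_L\leq\phi\text{ on }\partial B\quad&\Longrightarrow\quad Y_L\leq H_B\phi+Y'+4L^{7/4}\text{ on }B,\\
Y_L\geq\phi\text{ on }\partial B\quad&\Longrightarrow\quad Y_L\geq H_B\phi+Y''-4L^{7/4}\text{ on }B.
\end{align*}
\end{lemma}
\begin{proof}
By \eqref{eq:noise}, $u=u_{Q_L}^{1,0}$ is within $L^{7/4}$ of $(1-\zeta)e_L+Y_L$. Set $b_\pm\coloneqq\lfloor((1-\zeta)e_L+\phi\pm L^{7/4})^+\rfloor$. If $Y_L\leq\phi$ on $\partial B$, then $u\leq b_+\leq(1-\zeta)e_L+\phi+L^{7/4}$ there. Lemmas~\ref{lem:comp} and~\ref{lem:noise} give $u\leq H_Bb_++e_B-F_B^{1,b_+}+L^{7/4}$ on $B$. Since $H_Be_L=e_L-e_B$, the first implication holds with $Y'=\zeta e_B-F_B^{1,b_+}$. The second follows in the same way from $b_-$. Lemma~\ref{lem:restart}(a) identifies the laws.
\end{proof}

The rest of this section uses only Lemma~\ref{lem:local} and the fact that $F_L$ is the potential of a function with values in $[0,1]$. Both are preserved by replacing $(F_L,\zeta)$ with $(e_L-F_L,1-\zeta)$, which changes the sign of $Y_L$. We call this replacement \textbf{reflection}.

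\subsection{Nested intervals of densities}

\begin{definition}
A pair $(\zeta,\eps)$ is \textbf{admissible} at scale $\ell$ if $\eps\geq\ell^{-1/20}$ and
\[
\P\bigl(\max(\zeta e_\ell-F_\ell)>r\ell^2\bigr)\leq(\eps/r)^m\qquad\text{for all }r>0.
\]
\end{definition}

Decreasing $\zeta$ or increasing $\eps$ preserves admissibility.

\begin{lemma}[Improving the tail]\label{lem:renorm}
There is an integer $K\geq2^{20}$ such that the following holds for all large integers $\ell$. If $(\zeta,\eps)\in[-2,3]\times(0,1]$ is admissible at scale $\ell$, then $(\zeta-K^{1/4}\eps,\eps/2)$ is admissible at scale $L=K\ell$.
\end{lemma}
\begin{proof}
Constants in this proof do not depend on $K$. It suffices to consider $\eps/2\leq r\leq6d$. For a grid cube $z+Q_\ell\subseteq Q_L$, define
\[
\psi\coloneqq e_L+K^{1/2}\ell^2\one_{Q_L},\qquad\psi_z\coloneqq\psi+K^{1/2}G_{Q_L}\one_{z+Q_{4\ell}}.
\]
By \ref{F2}, $\psi\leq\psi_z\leq e_L+CK^{-1/2}L^2$. Set $t_0\coloneqq K^{1/4}\eps+r/(4d)$ and $t_j\coloneqq(1+K^{-3})^jt_0$. If $Y_L\leq t_0\psi_z$ for some $z$, then for large $K$,
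\[
(\zeta-K^{1/4}\eps)e_L-F_L\leq rL^2/2+Ct_0K^{-1/2}L^2\leq rL^2.
\]
We bound the probability that there is no such $z$.

\emph{Step 1: The barriers are strictly superharmonic.} Given $x\in Q_L$, let $B\subseteq Q_L$ be the grid cube of radius $\ell$ whose center is nearest to $x$ in each coordinate. If $x$ is in the core of $B$, then $e_B(x)\geq\ell^2/4$. Otherwise $x+Q_{L-|x|}$ lies in $B$ and has a face adjacent to the complement of $Q_L$, so $H_B\one_{Q_L}(x)\leq1-1/(2d)$. In both cases, for $\Psi\in\{\psi,\psi_z\}$,
\[
(\Psi-H_B\Psi)(x)\geq\ell^2/4,\qquad\text{and}\qquad(\psi_z-H_B\psi_z)(x)\geq K^{1/2}\ell^2/(4d)\quad\text{if }B\subseteq z+Q_{4\ell}.
\]

\emph{Step 2: Sliding.} Suppose that $Y_L\leq t_0\Psi$ fails, and let $j\geq1$ be least with $Y_L\leq t_j\Psi$. Since $Y_L\leq3e_L$, we have $t_j\leq6$, which leaves $O(K^3\log L)$ possible values of $j$. At some $x\in Q_L$,
\[
Y_L(x)>t_{j-1}\Psi(x)\geq t_j\Psi(x)-Ct_j\ell^2/K.
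\]
Apply Lemma~\ref{lem:local} with $\phi=t_j\Psi$ to the cube $B$ of Step~1. Since $t_j\geq\ell^{-1/20}$, the error $4L^{7/4}$ is $o(t_j\ell^2)$ as $\ell\to\infty$. Hence the function $Y'$ attached to $(B,t_j\Psi)$ satisfies $\max Y'>t_j\ell^2/8$. If $\Psi=\psi_z$ and $B\subseteq z+Q_{4\ell}$, it satisfies $\max Y'>K^{1/2}t_j\ell^2/(8d)$.

\emph{Step 3: Counting.} If no $z$ works, apply Step~2 to $\psi$, and let $z$ be the center of the resulting cube. Then apply Step~2 to $\psi_z$. The second cube either lies in $z+Q_{4\ell}$ or uses instructions disjoint from those of the first. There are at most $CK^d$ cubes, and $\sum_jt_j^{-m}\leq CK^3t_0^{-m}$. The probability in question is therefore at most
\[
CK^{d+3}\Bigl(\frac{\eps}{K^{1/2}t_0}\Bigr)^m+CK^{2d+6}\Bigl(\frac\eps{t_0}\Bigr)^{2m}+e^{-L^{1/8}}\leq\frac CK\Bigl(\frac\eps r\Bigr)^m+e^{-L^{1/8}}.
\]
Here we used $t_0\geq K^{1/4}\eps$, $t_0\geq r/(4d)$, and $m/4=2d+7$. Taking $K$ and then $\ell$ large makes the bound at most $(\eps/(2r))^m$. Finally, $\eps/2\geq L^{-1/20}$ because $K\geq2^{20}$.
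\end{proof}

Fix this $K$, set $\Gamma\coloneqq4K^{1/4}$, fix a large $\ell_0$, and define
\[
a_n^-\coloneqq\max\{\zeta-\Gamma\eps:(\zeta,\eps)\text{ is admissible at scale }\ell_n\}.
\]
The pair $(0,\ell_n^{-1/20})$ is admissible, so $a_n^-\geq-1$. By \ref{F1}, every admissible pair satisfies
\begin{equation}\label{eq:median}
\P\bigl(F_{\ell_n}(0)/e_{\ell_n}(0)\geq\zeta-2\eps\bigr)\geq1-2^{-m}>1/2,
\end{equation}
and hence $\zeta-2\eps\leq1$. The admissible pairs with $\zeta-\Gamma\eps\geq-1$ thus form a closed subset of $[-1,3]\times[\ell_n^{-1/20},1]$. So the maximum is attained, at a pair $(\zeta_n,\eps_n)$, and Lemma~\ref{lem:renorm} gives
\begin{equation}\label{eq:mono}
a_{n+1}^-\geq a_n^-+\eps_n.
\end{equation}

Define $a_n^+$ so that $1-a_n^+$ is the same maximum after reflection. By \eqref{eq:median} and its reflection, $a_n^-\leq a_n^+$, $a_n^-\leq1$, and $a_n^+\geq0$. The intervals $[a_n^-,a_n^+]$ are therefore nested, and their lengths $w_n$ satisfy $\eps_n\leq w_n\leq3$. If $\zeta$, $a_n^-$, and $a_n^+$ lie in an interval of length $w$, then $\zeta\leq\zeta_n+w$ and $\eps_n\leq w$. Together with reflection and \ref{F1}, this gives
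\begin{equation}\label{eq:two}
\P\bigl(\|\zeta e_{\ell_n}-F_{\ell_n}\|>r\ell_n^2\bigr)\leq(C_0w/r)^m\qquad\text{for all }r>0,
\end{equation}
with $C_0=C_0(d)$. It remains to show that $w_n$ decays geometrically.

\subsection{Regularity}

\begin{lemma}\label{lem:reg}
There is $c_1\in(0,1)$ with the following property. Let $L=\ell_n$ be large, let $\zeta\in[-2,3]$, and let $L^{-1/20}\leq W\leq3$. Suppose that for $0\leq j\leq n$ and $r>0$,
\begin{equation}\label{eq:hyp}
\P\bigl(\|Y_{\ell_{n-j}}\|>r\ell_{n-j}^2\bigr)\leq(2^{j+1}C_0W/r)^m.
\end{equation}
Then, with probability at least $3/4$, we have $|Y_L(x)-Y_L(0)|\leq WL^2/4$ for all $x\in Q_{c_1L}$.
\end{lemma}
\begin{proof}
Set $V\coloneqq Y_L/(WL^2)$, $\delta(x)\coloneqq L+1-|x|$, and
\[
S\coloneqq\max_{x\in Q_L,\ y\neq x}|V(x)-V(y)|\Bigl(\frac{\delta(x)}{|x-y|}\Bigr)^{1/2}.
\]
By \eqref{eq:hyp} there is a constant $r_0\geq1$ with $\P(\|V\|>r_0)\leq1/8$. It suffices to find a constant $\Lambda$ with $\P(\|V\|\leq r_0,\ S>\Lambda)\leq1/8$. We choose a large constant $A$ first and $\Lambda$ afterwards.

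\emph{Step 1: The worst scale.} On this event let $(x,y)$ attain $S$. Write $R=|x-y|$ and $\mu=|V(x)-V(y)|$. Since $\mu\leq2r_0$, we have $R\leq(2r_0/\Lambda)^2\delta(x)$. By \ref{F3}, $\mu\leq CR/(WL)$, so $\Lambda\leq C(R/L)^{1/2}/W$. Hence $R\geq W^2L\geq L^{9/10}$. Choose $s=LK^{-j}$ with $AR\leq s<KAR$. For large $\Lambda$ we have $s\leq\delta(x)/10$, $1\leq j\leq n$, and
\begin{equation}\label{eq:mu}
\mu\geq\Lambda(2KA)^{-1/2}K^{-j/2}\geq K^{-j/2}\geq L^{-1/20}.
\end{equation}

\emph{Step 2: $V$ is far from harmonic.} Let $B$ be a grid cube of radius $s$ with $x$ in its core. Then $\delta\geq\delta(x)/2$ on $\overline B$, so the definition of $S$ gives
\begin{equation}\label{eq:holder}
|V(x')-V(y')|\leq\mu\,(2|x'-y'|/R)^{1/2}\qquad\text{for }x',y'\in\overline B.
\end{equation}
By \ref{F4}, $|H_BV(x)-H_BV(y)|\leq C\mu(R/s)^{1/2}\leq\mu/4$, where the last inequality fixes $A$. Hence $|V-H_BV|\geq3\mu/8$ at $x$ or at $y$.

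\emph{Step 3: A net of boundary data.} Let $\bar\mu\in(\mu/2,\mu]$ be a power of two. By \eqref{eq:holder} and $R>s/(KA)$, there is a deterministic partition of $\overline B$ into at most $C$ cells on each of which $V$ oscillates by at most $\bar\mu/32$. Rounding gives a function $\phi$ with $|V-\phi|\leq\bar\mu/16$ on $\overline B$ that is constant on cells and takes values in $(\bar\mu/32)\Z$. It has oscillation at most $C\bar\mu$ and norm at most $2r_0$. There are at most $C/\bar\mu$ such functions. By \eqref{eq:mu}, for each $j$ there are at most $CK^{j(d+1)}$ triples $(B,\bar\mu,\phi)$, with $C$ independent of $\Lambda$.

Apply Lemma~\ref{lem:local} to the data $WL^2(\phi\pm\bar\mu/16)$. The normalized error is at most $4L^{-1/5}\leq\mu/16$. By Step~2, one of the two resulting copies of $Y_s$ has norm greater than $\mu WL^2/8\geq c\Lambda WK^{3j/2}s^2$. By \eqref{eq:hyp}, the probability that this happens for some $j$ and some triple is at most
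\[
\sum_{j\geq1}CK^{j(d+1)}\bigl(C2^jK^{-3j/2}/\Lambda\bigr)^m\leq C\Lambda^{-m}.
\]
Together with the discarded negligible events, this is below $1/8$ for large $\Lambda$ and $L$.
\end{proof}

\subsection{Contraction via traps}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
We choose constants $i,\gamma,\beta,J,\kappa$ below, in that order, with $i<J$ and $\kappa\leq1$. Set $\theta\coloneqq(1+\kappa)^{-1/J}\geq1/2$. We claim that $w_n\leq A\theta^n$ for all $n$ if $A$ is large. The proposition then follows from \eqref{eq:two}, with $\zeta_*$ the common point of the intervals.

Suppose that the claim first fails at $N$, and put $W\coloneqq A\theta^N<3$. Increasing $A$ makes $N$ as large as we wish. Write
\[
L\coloneqq\ell_N,\qquad\ell\coloneqq\ell_{N-i},\qquad s\coloneqq\ell_{N-J},\qquad\zeta\coloneqq a_{N-J}^-.
\]
The interval $[a_{N-J}^-,a_{N-J}^+]$ has length greater than $W$. The ratio $F_\ell(0)/e_\ell(0)$ lies on one side of its midpoint with probability at least $1/2$. By reflection we may assume that this is the upper side, so that
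\begin{equation}\label{eq:half}
\P\bigl(Y_\ell(0)\leq-W\ell^2/2\bigr)\geq1/2.
\end{equation}

\emph{Step 1: An accurate one-sided bound.} By the choice of $N$,
\begin{equation}\label{eq:stall}
a_N^--\zeta\leq w_{N-J}-w_N\leq\kappa W.
\end{equation}
By \eqref{eq:mono}, $\eps_n\leq\kappa W$ for $N-J\leq n<N$. Hence $(\zeta,\kappa W)$ is admissible at these scales, and by Lemma~\ref{lem:renorm} also at scale $L$. In particular $W\geq s^{-1/20}$, so $L^{7/4}=o(Ws^2)$ as $N\to\infty$. Moreover, with probability at least $1-\kappa^{m/2}$,
\begin{equation}\label{eq:base}
Y_L\leq\sqrt\kappa\,WL^2.
\end{equation}

\emph{Step 2: Finding a trap.} For $0\leq j\leq N-i$, the interval of index $\min(N-J,N-i-j)$ contains $\zeta$ and $a^\pm_{N-i-j}$, and has length at most $2^{j+1}W$. So \eqref{eq:two} verifies \eqref{eq:hyp} at scale $\ell$. By Lemma~\ref{lem:reg} and \eqref{eq:half}, with probability at least $1/4$ we have $Y_\ell\leq-W\ell^2/4$ on $Q_{c_1\ell}$.

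Set $p_0\coloneqq(8d\Gamma)^{-m}$ and choose $k$ with $(3/4)^k\leq p_0/2$. Choose $i$ so that $Q_{L/2}$ contains $k$ cubes $z+Q_\ell$ with disjoint closures. Apply Lemma~\ref{lem:local} to each of them with the constant function in \eqref{eq:base}. The $k$ copies of $Y_\ell$ are independent. So for small $\kappa$ and large $N$, with probability at least $1-3p_0/4$, the bound \eqref{eq:base} holds and one of the $k$ centers $z$ satisfies
\begin{equation}\label{eq:trap}
Y_L\leq-W\ell^2/5\quad\text{on }z+Q_{c_1\ell}.
\end{equation}

\emph{Step 3: Stopping the walk in the trap.} Let $g_z(x)$ be the probability that the walk from $x$ hits $z+Q_{c_1\ell/2}$ before leaving $Q_L$. By \ref{F3}, the sites where $e_L\geq L^2/(4\Gamma)$ are at distance at least $cL$ from $\partial Q_L$. By the invariance principle, $g_z$ is bounded below on them. So there is $\gamma\in(0,1)$ with
\begin{equation}\label{eq:gamma}
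\ell^2g_z/5\geq\gamma\bigl(e_L-L^2/(4\Gamma)\bigr).
\end{equation}
Set $\beta\coloneqq\gamma/(4\Gamma(2d+1))$. By gambler's ruin, $g_z\leq Cs/L$ off $Q_{L-2s}$. Choose $J$ so that this is at most $\beta$ and $4s<c_1\ell$. Consider the barriers
\[
\phi_{z,j}\coloneqq W\bigl(-\ell^2g_z/5+\beta e_L+\beta L^2+j\beta s^2/8\bigr),\qquad j\geq0.
\]
Assume \eqref{eq:base} and \eqref{eq:trap}, with $\sqrt\kappa\leq\beta/2$. Let $j$ be least with $Y_L\leq\phi_{z,j}$. It is bounded by a constant that does not depend on $\kappa$ or $N$.

If $j\geq1$, then $Y_L(x)>\phi_{z,j-1}(x)$ for some $x$. By \eqref{eq:base}, $x\in Q_{L-2s}$, and by \eqref{eq:trap}, $x\notin z+Q_{c_1\ell}$. So $x$ lies in the core of a grid cube $B\subseteq Q_L$ of radius $s$ on which $g_z$ is harmonic. Therefore
\[
(\phi_{z,j}-H_B\phi_{z,j})(x)=\beta We_B(x)\geq\beta Ws^2/4,
\]
and Lemma~\ref{lem:local} forces $\max Y'>\beta Ws^2/16$. By Step~1 this has probability at most $(16\kappa/\beta)^m$ for each of the boundedly many triples $(z,j,B)$. Taking $\kappa$ small, we find that $Y_L\leq\phi_{z,0}$ for some $z$ with probability at least $1-p_0$. By \eqref{eq:gamma}, on this event
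\begin{equation}\label{eq:gain}
(\zeta+\gamma W)e_L-F_L\leq\eps L^2,\qquad\text{where }\eps\coloneqq\gamma W/(2\Gamma).
\end{equation}

\emph{Step 4: Conclusion.} Require also $\kappa\leq\gamma/(4\Gamma)$, so that $\eps\geq2\kappa W\geq L^{-1/20}$. We check that $(\zeta+\gamma W,\eps)$ is admissible at scale $L$. For $r<\eps$ there is nothing to prove. For $\eps\leq r\leq4d\gamma W$, use \eqref{eq:gain} and $p_0\leq(\eps/r)^m$. For $r>4d\gamma W$, the event in the definition forces $\max Y_L>rL^2/2$, which has probability at most $(2\kappa W/r)^m\leq(\eps/r)^m$. Hence $a_N^-\geq\zeta+\gamma W/2$, contradicting \eqref{eq:stall}.
\end{proof}

\section{Random walk representation}\label{sec:rep}

We allow a constant reward $b\geq0$ for reaching the boundary:
\[
v(x)\coloneqq\sup_{T\leq T_D}\E_x\Bigl[\sum_{k<T}\bigl(\sigma(X_k)-\zeta_*\bigr)+b\one_{\{T=T_D\}}\Bigr].
\]
As in \citet[Section~3]{BPS}, conditioning on the first step gives $v=(\sigma-\zeta_*+Pv)^+$ on $D$ and $v=b$ off $D$. Thus, on $D$,
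\begin{equation}\label{eq:bellman}
\Delta v\leq\zeta_*-\sigma,\quad\text{with equality where }v>0,\qquad\text{and}\qquad|\Delta v|\leq\max(\|\sigma\|,1).
\end{equation}
By optional stopping, $v\leq\psi$ whenever $\psi\geq0$, $\psi\geq b$ off $D$, and $\Delta\psi\leq\zeta_*-\sigma$ on $D$. Set $\alpha_1\coloneqq\alpha_0/40$. All theorems in the introduction will hold with $\alpha\coloneqq\alpha_1/8$.

\begin{proposition}\label{prop:rep}
Let $D$ be a ball or cube of large radius $L$, let $\sigma\leq L^{\alpha_1}$ be deterministic, and let $b\in\N$ be at most $L^2$. Then $\P\bigl(\|u_D^{\sigma,b}-v\|>L^{2-\alpha_1}\bigr)\leq\exp(-L^{\alpha_1})$.
\end{proposition}
\begin{proof}
Write $u=u_D^{\sigma,b}$, $M\coloneqq\lceil L^{\alpha_1}\rceil$, and $\delta\coloneqq L^{-4\alpha_1}$. Choose $s\in\{\ell_n\}$ with $\delta L\leq s<K\delta L$. All cubes below are grid cubes of radius $s$ contained in $D$. By \eqref{eq:noise}, \eqref{eq:bellman}, and \ref{F3}, there is $t_0=CMsL\geq3ds^2+1$ such that, off a negligible event,
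\begin{equation}\label{eq:layer}
|u-v|\leq t_0\ \text{ outside the cores},\qquad v\text{ oscillates by less than }t_0\text{ on each cube}.
\end{equation}

\emph{Step 1: Barriers.} For a list $Z$ of fewer than $M$ centers of cubes, set $R_Z\coloneqq\bigcup_{z\in Z}(z+Q_{4s})$ and
\[
\phi_{Z,j}^\pm\coloneqq v\pm\bigl(\delta e_D+G_D\one_{R_Z}+t_0+j\delta s^2/16\bigr).
\]
By \ref{F2}, $|\phi_{Z,0}^\pm-v|\leq CL^{2-3\alpha_1}\leq L^{2-\alpha_1}$. Since $u,v\leq CML^2$, we only need $j\leq CM\delta^{-3}$. There are thus at most $\delta^{-d-4}$ pairs $(j,B)$ with $B$ a cube.

Let $F^\pm_{Z,j,B}$ be the retained potential in $B$ for the initial configuration $\sigma$ and the boundary data $\lfloor\max(\phi^\pm_{Z,j},0)\rfloor$. There are at most $\exp(CM\log L)$ of these local problems, so we may assume that \eqref{eq:noise} holds for all of them. Define
\[
E^\pm_{Z,j,B}\coloneqq\bigl\{\max_B\pm(\zeta_*e_B-F^\pm_{Z,j,B})\geq\delta s^2/8\bigr\}.
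\]
This event depends only on the instructions on $\overline B$. Apply Lemma~\ref{lem:restart}(b) for the sign $+$ and Lemma~\ref{lem:restart}(c) for the sign $-$. With Proposition~\ref{prop:conc}, they give
\begin{equation}\label{eq:bad}
\P(E^\pm_{Z,j,B})\leq(Cs^{-\alpha_0}/\delta)^m+e^{-L^{1/8}}\leq\delta^m.
\end{equation}

\emph{Step 2: Touching from above.} Suppose that $u\leq\phi^+_{Z,0}$ fails. Let $j$ be least with $u\leq\phi\coloneqq\phi^+_{Z,j}$, and choose $x$ with $u(x)>\phi(x)-\delta s^2/16$. By \eqref{eq:layer}, $x$ is in the core of a cube $B$. Lemma~\ref{lem:comp}, \eqref{eq:noise}, and \eqref{eq:bellman} give, on $B$,
\[
u\leq H_B\phi+G_B\sigma-F^+_{Z,j,B}+L^{7/4}\leq\phi+(\zeta_*-\delta)e_B-G_B\one_{R_Z}-F^+_{Z,j,B}+L^{7/4}.
\]
Since $e_B(x)\geq s^2/4$, we obtain the case $+$ of
\begin{equation}\label{eq:touch}
\pm(\zeta_*e_B-F^\pm_{Z,j,B})(x)\geq G_B\one_{R_Z}(x)+\delta s^2/8.
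\end{equation}

\emph{Step 3: Touching from below.} Suppose that $u\geq\phi^-_{Z,0}$ fails. Let $j$ be least with $u\geq\phi\coloneqq\phi^-_{Z,j}$, and choose $x$ with $u(x)<\phi(x)+\delta s^2/16$. Then $v(x)>u(x)+t_0\geq t_0$. By \eqref{eq:layer}, $x$ is in the core of a cube $B$ on which $v>0$. Equality therefore holds in \eqref{eq:bellman} on $B$, and
\[
u\geq H_B\phi-1+G_B\sigma-F^-_{Z,j,B}-L^{7/4}=\phi+(\zeta_*+\delta)e_B+G_B\one_{R_Z}-F^-_{Z,j,B}-1-L^{7/4}.
\]
This gives the case $-$ of \eqref{eq:touch}.

\emph{Step 4: Many independent failures.} The left side of \eqref{eq:touch} is at most $e_B(x)$, so $B\not\subseteq R_Z$. Hence $\overline B$ is disjoint from the closures of the cubes centered in $Z$. If $\|u-v\|>L^{2-\alpha_1}$, then one of Steps~2 and~3 applies to every list $Z$. Start from the empty list and repeatedly append the center of the cube found. This produces $M$ events $E^\pm_{Z,j,B}$ that depend on disjoint sets of instructions. By \eqref{eq:bad} and a union bound, the probability of this is at most $2(\delta^{m-d-4})^M$. Adding $e^{-L^{1/8}}$ for the discarded events proves the claim.
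\end{proof}

We will apply this to random $\sigma$. Suppose that $\sigma$ is i.i.d.\ Bernoulli, or counts at most $2\#D$ independent uniform points of $D$, and let $\bar\sigma$ be its mean at a site. By \ref{F2}, $G_D(x,y)\leq CL$ and $\sum_yG_D(x,y)^2\leq CL^3$. Bernstein's inequality then gives
\begin{equation}\label{eq:scenery}
\|G_D(\sigma-\bar\sigma)\|\leq L^{7/4}\qquad\text{off a negligible event}.
\end{equation}

\section{Subcritical regime}\label{sec:sub}

The odometer on $\Z^d$ is $u_\infty=\sup_Du_D^{\sigma,0}$, the supremum being over finite sets. An i.i.d.\ system fixates if and only if $u_\infty(0)<\infty$ almost surely \citep[Section~2]{Rolla}.

\begin{proof}[Proof of Theorems~\ref{thm:OS} and~\ref{thm:sub}]
Let $\sigma$ be i.i.d.\ Bernoulli of mean $\zeta$. Suppose first that $\zeta>\zeta_*$. The stopping time $T_{Q_L}$ and \eqref{eq:scenery} give $v(0)\geq(\zeta-\zeta_*)L^2-L^{7/4}$. By Proposition~\ref{prop:rep}, $u_\infty(0)=\infty$ almost surely. Since $\zeta_c\leq1$, this proves $\zeta_c\leq\zeta_*$.

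Suppose now that $\gamma\coloneqq\zeta_*-\zeta>0$. Take $D=Q_L$ and $b=b_L\coloneqq\lfloor\gamma L^2/16\rfloor$. On the event \eqref{eq:scenery}, the function
\[
\psi(x)\coloneqq\gamma\sum_{i=1}^d\bigl((|x_i|-3L/4)^+\bigr)^2+G_D(\sigma-\zeta)(x)+L^{7/4}
\]
is nonnegative, is at least $b_L$ off $D$, and satisfies $\Delta\psi\leq\zeta_*-\sigma$ on $D$. Hence $v\leq2L^{7/4}$ on $Q_{3L/4}$. By Proposition~\ref{prop:rep}, for $L\geq C\gamma^{-1/\alpha_1}$ the event
\[
\mathcal G_L\coloneqq\bigl\{u_{Q_L}^{\sigma,b_L}\leq b_{L/2}\text{ on }Q_{3L/4}\bigr\}
\]
has probability at least $1-2\exp(-L^{\alpha_1})$.

Suppose that $\mathcal G_{2^jL}$ holds for all $j\geq0$, and let $D'$ be finite. The bound $u_{D'}^{\sigma,0}\leq b_{2^jL}$ on $\partial Q_{2^jL}$ is trivial for large $j$. By Lemma~\ref{lem:comp} it passes from $j$ to $j-1$. Descending to $j=0$ and applying the lemma once more gives $u_{D'}^{\sigma,0}(0)\leq L^2$. Therefore
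\[
\P(u_\infty(0)>L^2)\leq C\exp(-L^{\alpha_1})\qquad\text{for }L\geq C\gamma^{-1/\alpha_1}.
\]
In particular the system fixates, so $\zeta_*=\zeta_c$. The last display proves Theorem~\ref{thm:sub}, and Proposition~\ref{prop:rep} with $b=0$ proves Theorem~\ref{thm:OS}.
\end{proof}

\section{Critical exponents and cutoff}\label{sec:exp}

In this section $D$ is a ball with center $x_0$ and large radius $L$. Set
\[
\rho(x)\coloneqq L+1-|x-x_0|_2,\qquad w\coloneqq L^{1-\alpha_1/2},\qquad\delta\coloneqq L^{-\alpha_1/4}.
\]
For $\sigma\equiv1$ and $b=0$ it is optimal never to stop early, so $v=(1-\zeta_c)e_D$. Proposition~\ref{prop:rep} and \eqref{eq:noise} show that $\eta\sim\pi_D$ satisfies
\begin{equation}\label{eq:pot}
\P\bigl(\|G_D(\eta-\zeta_c)\|>2L^{2-\alpha_1}\bigr)\leq2\exp(-L^{\alpha_1}).
\end{equation}

\subsection{Fluctuations and avalanches}

\begin{proof}[Proof of Theorem~\ref{thm:exp}\textup{(i)} and \textup{(ii)}]
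Choose $\chi\colon\Z^d\to[0,1]$ supported in $D$, equal to $1$ where $\rho\geq w$, and with $|\Delta\chi|\leq Cw^{-2}$. Then $\sum|\Delta\chi|\leq CL^{d-1}/w$ and $\sum_D(1-\chi)\leq CL^{d-1}w$. Summation by parts gives $\sum\chi\,(\eta-\zeta_c)=-\sum\Delta\chi\cdot G_D(\eta-\zeta_c)$. By \eqref{eq:pot},
\begin{equation}\label{eq:count}
\P\bigl(\bigl||\eta|-\zeta_c\#D\bigr|>C_1L^{d-\alpha_1/2}\bigr)\leq2\exp(-L^{\alpha_1})
\end{equation}
for a constant $C_1$. This proves (i).

For (ii) we follow \citet{JJM}. Starting from $\pi_D$, add $t=\lceil3C_1L^{d-\alpha_1/2}\rceil$ particles at $x$ one at a time. Every intermediate state has law $\pi_D$. If no avalanche leaves $D$, then the number of particles grows by $t$, which has probability at most $1/2$ by \eqref{eq:count}. So one avalanche leaves $D$ with probability at least $1/(2t)$.

Now let $d=1$ and $I=x+Q_k\subseteq D$. By Lemma~\ref{lem:comp}, the restriction of $\eta_D^{1,0}$ to $I$ is $\eta_I^{1,b}$, where $b$ consists of the two values of $u_D^{1,0}$ on $\partial I$. Off a negligible event both values are at most $CL^2$. For each deterministic $b$, Lemma~\ref{lem:restart}(a) gives $\eta_I^{1,b}\sim\pi_I$. By \eqref{eq:count} at radius $k$, the number of particles of $\eta$ in $I$ is within $C_1k^{1-\alpha_1/2}$ of $\zeta_c\#I$, except with probability $CL^4\exp(-k^{\alpha_1})+e^{-L^{1/8}}\leq1/4$. The preceding argument now applies with $I$ in place of $D$.
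\end{proof}

\subsection{Mixing}

A site is \textbf{visited} if it holds an active particle at some time during stabilization. The next lemma is a form of \citet[Theorem~1.2]{HJJM25}; we include a proof of the version we need.

\begin{lemma}\label{lem:TV}
Let $\xi$ be a deterministic configuration on $D$, possibly with sleeping particles. Let $\nu$ be the law of its stabilization, and let $p(y)$ be the probability that $y$ is not visited. Then $\|\nu-\pi_D\|_{\TV}\leq\sum_{y\in D}e_D(y)p(y)$.
\end{lemma}
\begin{proof}
Let $A_x$ be the Markov kernel that adds an active particle at $x$ and stabilizes, with $A_x$ the identity for $x\notin D$. Fix $y\in D$. Run $\xi$ until $y$ holds an active particle or all particles sleep, and call the result $\xi'$. By the abelian property, $\nu A_x$ is the law obtained by adding a particle to $\xi'$ at $x$ and stabilizing. If $y$ is active in $\xi'$, then a particle added at $y$ cannot sleep, and we may first move it to a uniform neighbor. Hence
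\[
\Bigl\|\nu A_y-\sum_zP(y,z)\,\nu A_z\Bigr\|_{\TV}\leq p(y).
\]
The measure-valued function $g(x)=\nu A_x-\nu$ vanishes off $D$, so $g=-G_D\Delta g$ and $\|g(x)\|_{\TV}\leq G_Dp(x)$. By Lemma~\ref{lem:restart}(a), $\nu\prod_{x\in D}A_x=\pi_D$. Markov kernels contract total variation, so telescoping gives $\|\nu-\pi_D\|_{\TV}\leq\sum_xG_Dp(x)=\sum_ye_D(y)p(y)$.
\end{proof}

\begin{lemma}[Reaching the boundary layer]\label{lem:visit}
Consider an initial configuration independent of the instructions, possibly with sleeping particles. Suppose that with probability at least $1-p$ its odometer satisfies
\begin{equation}\label{eq:lower}
u\geq\delta e_D-6L^{2-\alpha_1}\quad\text{on }D.
\end{equation}
Then each site of $D$ is visited with probability at least $1-p-2e^{-c\delta L}$.
\end{lemma}
\begin{proof}
Let $A\coloneqq\{x\in D:\rho(x)\leq w\}$. We have
\[
e_D\geq cL\rho\ \text{ on }D,\qquad e_A\leq Cw\rho\ \text{ on }A,\qquad G_A(x,x)\leq C\rho(x)\ \text{ for }x\in A.
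\]
The first bound follows from $e_D(x)\geq L^2-|x-x_0|_2^2$, after a bounded number of inward steps if $\rho(x)\leq2$. The second holds because $\rho\,(2w-\rho)$ is nonnegative on $\overline A$ and has Laplacian at most $-c$ on $A$. The third bounds the effective resistance from $x$ to $\partial D$ by the length of a path.

Set $b\coloneqq\lceil\delta e_D/2\rceil$ off $A$. On the event \eqref{eq:lower} we have $u\geq b$ off $A$, so all of $D\setminus A$ is visited. On the same event, $u$ dominates the least feasible function $f$ in $A$ for the initial configuration $0$, boundary data $b$, and capacity identically $1$. It remains to show that each $x\in A$ is likely to receive a jump counted by $f$.

The function $f$ is the odometer of internal aggregation: $b(y)$ independent walks jump from each $y\in\partial A$, and each settles at the first vacant site of $A$ it meets, unless it is first killed outside $A$. We use the argument of \citet{LBG}. Continue each settled walk until it exits $A$. The number $N$ of walks that hit $x$ is a sum of independent indicators. By reversibility,
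\[
\E N=\frac{H_Ab(x)}{G_A(x,x)}\geq\frac{\delta\,(e_D-e_A)(x)}{2G_A(x,x)}\geq\frac{c\delta L\rho(x)}{G_A(x,x)}\geq c\delta L.
\]
At most one walk settles at each site. So the number $N'$ of walks that hit $x$ at or after settling is stochastically dominated by a sum of independent indicators with mean $e_A(x)/G_A(x,x)$. This mean is at most $\E N/4$, since $w=o(\delta L)$. If $x$ receives no jump, then $N=N'$. By Chernoff's bounds, this has probability at most $2e^{-c\E N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}\textup{(iii)} and Theorem~\ref{thm:cutoff}]
By the abelian property, we may add the first $t$ particles at once, as a configuration $\sigma$. The distance to stationarity is nonincreasing in $t$. By Lemmas~\ref{lem:TV} and~\ref{lem:visit} and convexity of total variation, each upper bound follows once \eqref{eq:lower} holds at a suitable time with $p\leq C\exp(-L^{\alpha_1})$.

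For remixing, take $t=\lceil\delta\#D\rceil$. The initial state $\eta$ and the final state $\eta'$ both have law $\pi_D$. Apply \eqref{eq:scenery}, then \eqref{eq:noise} conditionally on $(\eta,\sigma)$, and then \eqref{eq:pot} twice. This gives
\[
u\geq G_D\sigma+G_D(\eta-\eta')-L^{7/4}\geq\delta e_D-4L^{2-\alpha_1}-2L^{7/4},
\]
which implies \eqref{eq:lower}. If $d=1$ and $\lceil C\delta L\rceil$ particles are added at the origin, then $\delta e_D\leq G_D\sigma\leq CL^2$, and the same argument applies.

For cutoff, take $t=\lceil(\zeta_c+\delta)\#D\rceil$. A function feasible for $\sigma$ together with any sleeping particles is feasible for $\sigma$ alone. So the odometer from any initial state is at least $u_D^{\sigma,0}$. Except with probability $\exp(-L^{\alpha_1})$, we have $\sigma\leq L^{\alpha_1}$. The stopping time $T_D$ and \eqref{eq:scenery} give $v\geq\delta e_D-L^{7/4}$, and Proposition~\ref{prop:rep} yields \eqref{eq:lower}.

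Finally, the chain started from the empty state has at most $t$ particles at time $t$. The lower bound in Theorem~\ref{thm:cutoff} therefore follows from Theorem~\ref{thm:exp}(i).
\end{proof}

\section{Open questions}

\subsubsection*{Values of the exponents}
\citet{JJM} conjecture that their three exponents exist and coincide. Our bounds for all three come from one estimate, but they prove neither existence nor equality. They are also far from the hyperuniformity conjectured by \citet{LS}.

\subsubsection*{Avalanches at bounded scales}
For $d=1$, Theorem~\ref{thm:exp}(ii) requires $k\geq(\log L)^{1/\alpha}$ because of the union bound over boundary data. Does the bound $k^{-1+\alpha}$ hold for large fixed $k$ as $L\to\infty$?

\end{document}
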